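\documentclass{amsart}
\usepackage{amssymb}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbS}{{\mathbb S}}
\newcommand{\bbI}{{\mathbb I}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\om}{{\omega}}
\newcommand{\ve}{{\varepsilon}}
\newcommand{\vf}{{\varphi}}
\newcommand{\ka}{{\kappa}}
\newcommand{\sig}{{\sigma}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sign}{sign}

\begin{document}
\title{Brownian motion of a heavy ball in an ideal gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a ball in $\bbR^d$, $d\geq 3$, which collides elastically with the atoms of an infinite ideal gas in thermal equilibrium (the Rayleigh gas). Its motion is known to become diffusive in limits of the parameters which suppress recollisions. We keep all parameters fixed. For any radius, density and temperature, and any ball at least $10^7$ times heavier than an atom, we show that its position $Q(t)$ can be coupled with a Brownian motion $W$ so that $|Q(t)-\sig W(t)|=O(t^{\frac12-\delta})$ a.s., where $\sig,\delta>0$. The invariance principle and the functional law of iterated logarithm follow. The coupling is built from estimates of conditional characteristic functions of blocks, as in the strong limit theorems of averaging theory. The weak dependence which this requires is derived from the mechanics.
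\end{abstract}
\maketitle

\section{Introduction}\label{sec1}

Let $Q(t)$ and $V(t)$ be the center and the velocity of a ball of radius $1$ and mass $\mu$ moving in $\bbR^d$ among point atoms of mass $1$ which do not interact with each other. All bodies move freely until an atom with velocity $v$ reaches the ball at a point $Q+\om$, $|\om|=1$. Then the pair $(V,v)$ is replaced by
\begin{equation}\label{1.1}
J(V,v)=\big(V-\ka a\om,\ v+(2-\ka)a\om\big),\qquad a=(V-v)\cdot\om,\quad \ka=\frac 2{\mu+1},
\end{equation}
which is the law of elastic collisions. Only the initial state is random: the atoms form a Poisson field and all velocities are Maxwellian. This is the Rayleigh gas, the classical mechanical model of a Brownian particle. The basic question about it (see \cite{ST2} and \cite{Spo}) is whether
\begin{equation}\label{1.2}
Q^\ve(t)=\sqrt\ve\,Q(t/\ve)
\end{equation}
converges to a Brownian motion as $\ve\to0$. The difficulty is that the gas remembers the path of the ball. An atom which was hit may be hit again at any later time, and atoms cannot arrive along lines which the ball has already swept.

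For $d=1$ and $\mu=1$ the convergence was proved by Harris \cite{Har} and Spitzer \cite{Spi}. For $d=1$ and other masses, Sinai and Soloveichik \cite{SS} and Sz\'asz and T\'oth \cite{ST1} obtained diffusive upper and lower bounds. Most other results remove the memory by changing the system along with the scale. Holley \cite{Hol} for $d=1$, and D\"urr, Goldstein and Lebowitz \cite{DGL} in higher dimensions, let the mass ratio and the density tend to infinity and obtained the Ornstein--Uhlenbeck process (see also \cite{KuL}). In the Boltzmann--Grad limit one obtains the linear Boltzmann equation (see \cite{Spo}, \cite{MST}), and a Brownian motion was reached in this way in \cite{BGS} even for interacting atoms. With fixed parameters, Erd\H os and Tuyen \cite{ET1}, \cite{ET2} studied models in which the heavy particle is confined by barriers transparent to the atoms. As far as we know, for the free ball with fixed parameters in dimension $d\geq2$ even the central limit theorem has remained open for all values of the parameters.

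Here we answer the question for heavy balls in all dimensions $d\geq3$. The only condition is $\mu\geq10^7$, and the density is arbitrary. For comparison, a grain one micron across is about $10^{10}$ times heavier than a molecule of air. We prove an almost sure approximation with a power rate, which is stronger than the convergence of (\ref{1.2}).

Our starting point is the method which Kifer \cite{Ki} used for fast-slow systems. He cuts the time axis into blocks and gaps, estimates the characteristic function of each block conditionally on the past with a polynomially small error, and turns this into a coupling with a Gaussian process by the theorem of Berkes and Philipp \cite{BP}. The method needs no Markov or regeneration structure, and any power in the error will do. This suits our problem, in which the position is the slow motion and the velocity is the fast one. The theorems of \cite{Ki} themselves do not apply, since they assume fast mixing. We prove only a very slow decay of dependence, on finite time windows, and compensate for this by an a priori moment bound which is almost diffusive.

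Both estimates come from the fast atoms. As observed already in \cite{Hol} and \cite{DGL}, an atom which is faster than the ball collides with it only once. Up to time $T$ the speed of the ball is of order $(\mu^{-1}\log T)^{1/2}$ at most, and atoms faster than that still arrive at a rate $T^{-O(1/\mu)}$. They act on $V$ as a weak reversible noise. This gives the moment bound, and it shows that the distant future hardly depends on the present value of $V$. A collision mixes $V$ with the normal velocity of the atom, so the future hardly depends on the latter either. But an atom with a large outward normal velocity may as well be absent. Thus a single atom has little influence, and a covariance identity for Poisson processes then yields the decay of dependence. Passing from invariance under a noise to further invariances by means of the dynamics is familiar from Hamiltonian systems with an added noise (see \cite{OVY}, \cite{FFL}). In our case the noise is a part of the mechanical system.

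The results are stated in Section \ref{sec2}. In Section \ref{sec3} we separate the fast atoms from the rest and prove the moment bound. Section \ref{sec4} treats the decay of dependence. Section \ref{sec5} contains the estimates of characteristic functions and the construction of the Brownian motion.

\section{Preliminaries and main results}\label{sec2}

\subsection{The mechanical system}
We choose units so that the radius of the ball, the mass of an atom and the temperature equal $1$. The remaining parameters are $\mu$ and the density $\rho>0$. Let $h$ and $h_1$ be the standard Gaussian densities on $\bbR^d$ and on $\bbR$, and let $H(V)=\mu^{d/2}h(\sqrt\mu\,V)$. We write $d\om$ for the surface measure on the unit sphere $\bbS\subset\bbR^d$ and $|\bbS|$ for its total mass.

An atom is described by $z=(x,v)$, where $x$, $|x|\geq1$, is its position relative to the center of the ball and $v$ is its velocity in the laboratory frame. A state of the system is $X=(V,\xi)$, where $\xi$ is a locally finite configuration of atoms. Let $\Pi$ be the Poisson law with the intensity
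\[
\nu(dz)=\rho\,\bbI_{|x|\geq1}\,h(v)\,dx\,dv ,
\]
and let $P(dV,d\xi)=H(V)dV\,\Pi(d\xi)$ be the Gibbs measure. Between collisions $\dot x=v-V$ for each atom. When $x=\om\in\bbS$ and $a=(V-v)\cdot\om>0$ we speak of a \emph{contact}, and the velocities change by (\ref{1.1}). This dynamics is defined $P$-a.s. for all $t\in\bbR$ and preserves $P$ (see Lemma \ref{lem3.2}). Hence $V(t)$ is a stationary process, and we set
\[
Q(t)=\int_0^tV(s)\,ds,\qquad \cF_{s,t}=\sig\{V(u):\ s\leq u\leq t\}.
\]

Throughout the paper we assume that
\begin{equation}\label{2.1}
d\geq3,\qquad \mu\geq10^7,\qquad \rho>0 .
\end{equation}
The letters $C,c$ denote positive constants which depend only on $d,\mu,\rho$ and may change from line to line. We write $\|\cdot\|_p$ for $L^p$ norms and fix a unit vector $e\in\bbR^d$.

\subsection{Almost sure approximation}
\begin{theorem}\label{thm2.1}
Assume (\ref{2.1}). Then there is $\sig>0$, with $\sig^2\geq(2\rho|\bbS|)^{-1}$, such that
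\begin{equation}\label{2.2}
\big|E|Q(t)|^2-d\sig^2t\big|\leq Ct^{59/60}\quad\mbox{for all } t\geq1 .
\end{equation}
Moreover, the mechanical system with the initial distribution $P$ and a standard $d$-dimensional Brownian motion $W$ can be realized on one probability space so that, as $t\to\infty$,
\begin{equation}\label{2.3}
\sup_{0\leq s\leq t}|Q(s)-\sig W(s)|=O(t^{\frac12-\delta})\quad\mbox{a.s.},\qquad \delta=\frac1{7000d}.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor2.2}
Assume (\ref{2.1}). As $\ve\to0$, the processes $Q^\ve$ from (\ref{1.2}) converge weakly in $C([0,1],\bbR^d)$ to $\sig W$. With probability one, the limit points of $(2\sig^2\log\log\frac1\ve)^{-1/2}Q^\ve$ in this space are exactly the absolutely continuous functions $y$ with $y(0)=0$ and $\int_0^1|\dot y|^2dt\leq1$.
\end{corollary}

\subsection{Moments and decay of dependence}
Apart from the positivity of $\sig$, Theorem \ref{thm2.1} will follow from stationarity, isotropy and the next result.

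\begin{theorem}\label{thm2.3}
Assume (\ref{2.1}).

(i) For all $t\geq1$,
\begin{equation}\label{2.4}
\|Q(t)\|_8\leq Ct^{\frac12+\frac{300}\mu}.
\end{equation}

(ii) Let $n\geq2$ be a real number, $g$ be $\cF_{-n^4,0}$-measurable, $f$ be $\cF_{n,n^4}$-measurable and $|f|,|g|\leq1$. Then
\begin{equation}\label{2.5}
|\Cov(g,f)|\leq Cn^{-2/25}.
\end{equation}
\end{theorem}

\begin{remark}\label{rem2.4}
The numerical constants are not optimized, but the method does need a large mass ratio, and it says nothing about light balls. The assumption $d\geq3$ is needed in (\ref{4.10}), where we bound the measure of free paths which meet the ball both in the past and in the distant future. The cases $d=1,2$ are not covered.
\end{remark}

\section{Auxiliary estimates}\label{sec3}

\subsection{General lemmas}
For a function $F$ of the configuration set $D_zF(\xi)=F(\xi+\delta_z)-F(\xi)$. We use two standard facts about Poisson processes, the Mecke formula and a covariance identity (Theorems 4.1 and 20.2 in \cite{LP}).

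\begin{lemma}\label{lem3.1}
(i) For any measurable $F\geq0$,
\begin{equation}\label{3.1}
E\sum_{z\in\xi}F(z,\xi)=\int EF(z,\xi+\delta_z)\,\nu(dz).
\end{equation}
(ii) Let $\xi^\theta$ be obtained from $\xi$ by keeping each atom independently with probability $\theta$ and adding an independent Poisson configuration of intensity $(1-\theta)\nu$, so that $\xi^\theta$ also has the law $\Pi$. If $F,G$ are bounded and $DF,DG\in L^2(\Pi\times\nu)$, then
\begin{equation}\label{3.2}
\Cov_\Pi(G,F)=\int_0^1\!\!\int E\big(D_zG(\xi)\,D_zF(\xi^\theta)\big)\,\nu(dz)\,d\theta .
\end{equation}
\end{lemma}

Let $I\subset(0,\infty)$ be an interval or the empty set. We define a flow $\Phi^I_t$ by changing one rule of the mechanical evolution: at a contact with $a\in I$ the atom is moved from $\om$ to $-\om$ and no velocity changes. Contacts with $a\notin I$ remain elastic, so $\Phi^\emptyset$ is the true dynamics. A trajectory is \emph{well defined} if it has finitely many contacts in bounded time intervals and they occur one at a time.

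\begin{lemma}\label{lem3.2}
The flow $\Phi^I$ is well defined $P$-a.s. and preserves $P$. For $I=\emptyset$ and all $t\geq1$, $U>0$,
\begin{equation}\label{3.3}
P\Big\{\sup_{0\leq s\leq t}|V(s)|>U\Big\}\leq Ct\,e^{-\mu U^2/3}.
\end{equation}
\end{lemma}
\begin{proof}
This is the usual argument for billiards (cf. Chapter 6 of \cite{CFS}). First replace $\bbR^d$ by a torus of side $L$, so that the number of atoms is finite. The flux of the Gibbs measure through the boundary of the phase space is the finite measure
\begin{equation}\label{3.4}
|a|\,\rho\,d\om\,h(v)dv\,P(dV,d\xi),
\end{equation}
where $(\om,v)$ is the atom on the sphere and $\xi$ consists of the other atoms. The map $J$ is a linear involution which preserves $\mu|V|^2+|v|^2$ and sends $a$ to $-a$. The map $\om\mapsto-\om$ also sends $a$ to $-a$. So the contact rule is a bijection from incoming to outgoing states which preserves (\ref{3.4}). Hence the map from one contact to the next preserves (\ref{3.4}), and tangential and multiple contacts occur only on a null set of trajectories. By the Poincar\'e recurrence theorem the times between contacts have an infinite sum a.e. Thus the flow is well defined a.e. and preserves the Gibbs measure, and (\ref{3.4}) gives the mean number of contacts of any given type per unit time.

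The event in (\ref{3.3}) requires that $|V|>U$ at time $0$ or just after a contact. Its probability on the torus is therefore at most $Ct\int_{|V|>U}(1+|V|)H(V)dV\leq Cte^{-\mu U^2/3}$, uniformly in $L$.

Now take for the atoms on the torus those atoms of the infinite configuration which lie in $[-L/2,L/2]^d$. Fix $t$ and $R$. With probability tending to $1$ as $L\to\infty$, we have $\int_{-t}^t|V(s)|ds\leq\sqrt L$ on the torus, and every atom of the infinite configuration satisfies $t|v|\leq(L+|x|)^{1/2}$. On this event, for large $L$, the infinite system is well defined on $[-t,t]$ and has the same $V$ and the same atoms in $\{|x|\leq R\}$ as the periodic one. All assertions pass to the limit.
\end{proof}

\subsection{Approximation by a Markov process}
For a time horizon $T$ set
\begin{equation}\label{3.5}
U=\Big(\frac{30\log T}{\mu}\Big)^{1/2},\qquad I=[3U,6U],\qquad \Phi=\Phi^I .
\end{equation}
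We always take $T$ so large that $U\geq1/\ka$. Note that $e^{-\mu U^2/3}=T^{-10}$, while $e^{U^2}=T^{30/\mu}$ is a very small power of $T$. Define the jump generator
\begin{equation}\label{3.6}
S\vf(V,\xi)=\rho\int_\bbS\int_I\big(\vf(V-\ka a\om,\xi)-\vf(V,\xi)\big)\,a\,h_1(V\cdot\om-a)\,da\,d\om .
\end{equation}
The jump from $V$ to $V'=V-\ka a\om$ is undone by the jump with the parameters $(-\om,a)$, and conservation of energy gives
\[
H(V)h_1(V\cdot\om-a)=H(V')h_1(-V'\cdot\om-a).
\]
So $S$ is self-adjoint in $L^2(P)$. Its total jump rate is at most $\lambda=6U\rho|\bbS|$. Its Dirichlet form is
\[
\cE(\vf)=-\langle\vf,S\vf\rangle=\frac\rho2\,E\int_\bbS\int_I\big(\vf(V-\ka a\om,\xi)-\vf(V,\xi)\big)^2a\,h_1(V\cdot\om-a)\,da\,d\om ,
\]
and $\|S\vf\|_2^2\leq2\lambda\,\cE(\vf)$.

Let $X(t)$ be the Markov process which follows $\Phi$ and, at the times of an independent Poisson clock of rate $\lambda$, makes a step with the transition operator $\mathrm{Id}+\lambda^{-1}S$. Both operations preserve $P$, so we obtain a stationary process on the whole time axis. Its time reversal follows $\Phi_{-t}$ and has the same jumps. Its semigroup in $L^2(P)$ is $e^{t(A+S)}$, where $A$ is the skew-adjoint generator of $\Phi$ and $S$ is a bounded perturbation. We call $X(t)$ the \emph{auxiliary process} and keep the notation $V(t),Q(t)$ for its ball.

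Let the ball move along a given path from time $0$, and let $z$ be an additional freely moving atom. Denote by $s$ and $\om$ the time and the place of its first contact. Then $x=\om+Q(s)-sv$, and in the variables $(s,\om,v)$,
\begin{equation}\label{3.7}
\nu(dz)=\rho\,\chi(s,\om,v)\,a_+\,h(v)\,dv\,d\om\,ds,\qquad a=(V(s-)-v)\cdot\om .
\end{equation}
Here $\chi=1$ if the free path traced back from $(s,\om,v)$ avoids the ball during $[0,s)$, and $\chi=0$ otherwise.

\begin{lemma}\label{lem3.3}
In the true system (in $\bbR^d$ or on a torus) and in the auxiliary process, consider the first contacts $(s,\om,v)$ of the atoms after time $0$. This marked point process has the right hand side of (\ref{3.7}) as its compensator, with respect to the filtration generated by $V(0)$, the first contacts and the jumps due to $S$, if any.
\end{lemma}
\begin{proof}
Let $Z(s,\om,v)\geq0$ be predictable, and apply (\ref{3.1}) to the sum of $Z$ over all first contacts. Before the first contact of the added atom $z$ the system evolves as it does without $z$. So both this contact and the value of $Z$ at it can be computed from the evolution without $z$. It remains to change variables by (\ref{3.7}).
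\end{proof}

The next observation will be used several times. If $|V|\leq U$ during a time interval and $|v\cdot\om|>U$, then $x\cdot\om$ is strictly monotone along the free path of the atom. Therefore, within this interval,
\begin{equation}\label{3.8}
\begin{gathered}
\mbox{an atom at $\om\in\bbS$ with $v\cdot\om>U$ has no later contacts,}\\
\mbox{an atom at $\om\in\bbS$ with $v\cdot\om<-U$ has no earlier contacts.}
\end{gathered}
\end{equation}

\begin{lemma}\label{lem3.4}
On any time interval of length at most $2T$, the laws of $V(\cdot)$ in the true system and in the auxiliary process coincide on the set of paths with $\sup|V|\leq U$. The complement of this set has probability at most $CT^{-9}$ for both.
\end{lemma}
\begin{proof}
By stationarity we may assume that the interval starts at $0$. Stop both processes at the first time when $|V|>U$. Until then, a contact with $a\geq3U$ has $v\cdot\om\leq-2U$. By (\ref{3.8}) it is a first contact, and $\chi=1$ for all such parameters. The atom leaves this contact with an outward normal velocity at least $2U$, whether it is reflected or moved to $-\om$, unless the process stops there. So it does not return.

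Let $N$ be the marked point process with points of two kinds. Those of the first kind are the first contacts $(s,\om,v)$ with $a\notin I$. Those of the second kind are the triples $(s,\om,a)$ with $a\in I$, which come from collisions in the true system and from jumps due to $S$ in the auxiliary process. All repeated contacts have $a<3U$, so they are elastic in both systems, and only atoms of the first kind take part in them. Hence the stopped path $V(\cdot)$ is the same nonanticipating function of $(V(0),N)$ in both systems.

By Lemma \ref{lem3.3}, points of the first kind have the same compensator in both systems. For the second kind in the true system we integrate (\ref{3.7}), with $\chi=1$, over the tangential part of $v$. This gives $\rho\,a\,h_1(V(s-)\cdot\om-a)\,da\,d\om\,ds$, as in (\ref{3.6}). These compensators are predictable functionals of $(V(0),N)$. The initial law and the compensator in the natural filtration determine the law of a marked point process (\cite{Jac}, Theorem 3.4), so the stopped paths have the same law. The last assertion follows from (\ref{3.3}) and (\ref{3.5}).
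\end{proof}

\subsection{Moment estimates}
Set $B=\{V:|V|\leq U\}$ and $\bar\vf(\xi)=\int\vf(V,\xi)H(V)dV$.

\begin{lemma}\label{lem3.5}
For any $\vf\in L^2(P)$,
\begin{equation}\label{3.9}
\int\!\!\int_B\!\int_B\big(\vf(V,\xi)-\vf(V',\xi)\big)^2H(V)H(V')\,dV\,dV'\,\Pi(d\xi)\leq Ce^{19U^2}\cE(\vf).
\end{equation}
In particular, if $|\vf|\leq1$ then $\|\vf-\bar\vf\|_2^2\leq Ce^{19U^2}\cE(\vf)+CT^{-10}$.
\end{lemma}
\begin{proof}
We omit $\xi$ and the integration over it. Let $V\in B$ and $V'=V+r\om$ with $0\leq r\leq1$. For $a\in[4U,5U]$ put $a'=a+r/\ka\in I$. Then $V-\ka a\om=V'-\ka a'\om$, and so
\[
(\vf(V)-\vf(V'))^2\leq2\big(\vf(V)-\vf(V-\ka a\om)\big)^2+2\big(\vf(V')-\vf(V'-\ka a'\om)\big)^2 .
\]
Both $h_1(V\cdot\om-a)$ and $h_1(V'\cdot\om-a')$ are at least $e^{-18U^2-CU}$, and $H(V)\leq e^{CU}H(V')$. We average over $a$ and integrate against $H(V)dV\,d\om\,r^{d-1}dr$, passing to the variables $V',a'$ in the last term. This gives
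\begin{equation}\label{3.10}
\int_B\int_{|V'-V|\leq1}(\vf(V)-\vf(V'))^2H(V)\,dV'dV\leq Ce^{18U^2+CU}\cE(\vf).
\end{equation}

For arbitrary $V,V'\in B$ let $k=\lceil2U\rceil$ and $V_j=V+\frac jk(V'-V)$. Then $V_j\in B$, $|V_{j+1}-V_j|\leq1$ and $H(V)H(V')\leq H(0)H(V_j)$. The map $(V,V')\mapsto(V_j,V_{j+1})$ has the Jacobian $k^{-d}$. By the Cauchy--Schwarz inequality, the left hand side of (\ref{3.9}) is at most $H(0)k^{d+2}$ times that of (\ref{3.10}), which proves (\ref{3.9}). The last assertion follows since $P\{V\notin B\}\leq CT^{-10}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2.3}(i)]
By stationarity $\|Q(t)\|_{16}\leq Ct$, so we may assume that $t$ is large. Take $T=t$ and $F(V)=(V\cdot e)\bbI_B(V)$. Since $\int FH\,dV=0$ and $\int_BH\,dV\geq\frac12$, for any real $\vf$ with $\|\vf\|_2=1$ we have by (\ref{3.9}),
\begin{align*}
|\langle F,\vf^2\rangle|&\leq2U\int\!\!\int_B\!\int_B|\vf^2(V,\xi)-\vf^2(V',\xi)|\,H(V)H(V')\,dV\,dV'\,\Pi(d\xi)\\
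&\leq CU\big(e^{19U^2}\cE(\vf)\big)^{1/2}.
\end{align*}
Hence $S+\theta F\leq C\theta^2e^{20U^2}$ as a quadratic form, for each $\theta\in\bbR$.

Let $Y=\int_0^tF(V(s))ds$ for the auxiliary process. Since $A$ is skew-adjoint, the Feynman--Kac formula gives, as in Appendix 1 of \cite{KL},
\[
Ee^{\theta Y}=\langle1,e^{t(A+S+\theta F)}1\rangle\leq\exp\big(C\theta^2e^{20U^2}t\big)\quad\mbox{for all }\theta\in\bbR.
\]
So $\|Y\|_8\leq Ce^{10U^2}\sqrt t=Ct^{\frac12+\frac{300}\mu}$. By Lemma \ref{lem3.4} and the H\"older inequality, in the true system
\[
\|Q(t)\cdot e\|_8\leq\|Y\|_8+\|Q(t)\|_{16}\,(Ct^{-9})^{1/16}\leq Ct^{\frac12+\frac{300}\mu}.\qedhere
\]
\end{proof}

\section{Decay of dependence}\label{sec4}

In this section we prove Theorem \ref{thm2.3}(ii). We may assume that $n$ is large and that $f,g$ are real. Take $T=n^4$ and view $f,g$ as functionals of the path $V(\cdot)$. By Lemma \ref{lem3.4} it suffices to prove (\ref{2.5}) for the auxiliary process, and only this process is considered below.

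For $0\leq t\leq n$ let $\vf_t(X)$ be the expectation of $f$ for the process started from the state $X$ at time $t$. We put $f=0$ on trajectories which are not well defined up to time $T$. Thus $\vf_t$ is defined at every state and $|\vf_t|\leq1$. This includes states with an atom on $\bbS$; if this atom is incoming, its contact takes place at once. Conditioning on the first ring of the Poisson clock, we see that along any well defined piece of a $\Phi$-trajectory,
\begin{equation}\label{4.1}
\vf_t(X)-\vf_{t+s}(\Phi_sX)=\int_0^sS\vf_{t+u}(\Phi_uX)\,du .
\end{equation}
In $L^2(P)$ we have $\vf_t=e^{(n-t)(A+S)}\vf_n$, and so
\[
2\int_0^n\cE(\vf_t)\,dt=\|\vf_n\|_2^2-\|\vf_0\|_2^2\leq1 .
\]
This identity is clear for $\vf_n$ in the domain of $A$, and it extends to $L^2(P)$ because $S$ is bounded. By Lemma \ref{lem3.5},
\begin{equation}\label{4.2}
\frac1n\int_0^n\big(\|\vf_t-\bar\vf_t\|_2^2+\|S\vf_t\|_2^2\big)\,dt\leq Ce^{19U^2}n^{-1}.
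\end{equation}

We want to estimate the effect of one more atom placed on the surface of the ball. On the tuples $(t,\om,v,V,\xi)$ introduce the measure
\[
dm=n^{-1}\bbI_{[1,n-1]}(t)\,dt\;\rho\,d\om\;h(v)dv\;P(dV,d\xi),
\]
whose total mass is at most $\rho|\bbS|$, and let $\|\cdot\|_m$ be the norm of $L^2(m)$. Set
\[
\psi=\vf_t(V,\xi+\delta_{(\om,v)}),\qquad\Delta=\psi-\vf_t(V,\xi),\qquad\beta=e^{10U^2}n^{-1/6}.
\]
As before, a bar denotes integration against $H(V)dV$.

\subsection{Changing the velocity of the ball at a contact}
States with an atom on $\bbS$ form a $P$-null set, so (\ref{4.2}) does not apply to $\psi$ directly. We connect two such states by a small triangle in space-time, whose other two vertices are typical states.

\begin{lemma}\label{lem4.1}
$\|\psi-\bar\psi\|_m\leq C\beta$.
\end{lemma}
\begin{proof}
Put $\tau=n^{-1/3}$ and $\ell=\log n\geq U$. Extend $m$ by two independent variables: $\tilde V$ with the density $H$, and $r$ uniform on $(0,\tau/(2U))$. Let $\tilde\psi$ and $\tilde a$ denote $\psi$ and $a=(V-v)\cdot\om$ with $\tilde V$ in place of $V$. It suffices to show that $\|\psi-\tilde\psi\|_m\leq C\beta$.

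Call a tuple \emph{regular} if $V,\tilde V\in B$, $|v|\leq\ell$, $|a|\geq\tau$, $|\tilde a|\geq\tau$, and every atom $(x,w)$ of $\xi$ satisfies $|x+uw|>1+8\tau\ell$ for all $|u|\leq2\tau$. The other tuples have total measure at most $C\tau\ell\leq C\beta^2$, so we consider only regular ones. Define
\[
s=-r\sign a,\qquad q=-\tau\sign\tilde a,\qquad\tilde s=s+q,\qquad V^*=\tilde V+\frac sq(\tilde V-V).
\]
Then $sa<0$, $\tilde s\tilde a<0$, $|\tilde s|\leq2\tau$, $|V^*-\tilde V|\leq1$ and $sV+qV^*=\tilde s\tilde V$.

Let $\xi^+=\xi+\delta_{(\om,v)}$. Let $\eta$ and $\tilde\eta$ be the configurations obtained by shifting the position of each atom $(x,w)$ of $\xi^+$ by $s(w-V)$ and by $\tilde s(w-\tilde V)$, respectively. Free motion during the signed times $s$, $q$ and $\tilde s$ maps, respectively,
\begin{equation}\label{4.3}
(V,\xi^+)\mapsto(V,\eta),\qquad(V^*,\eta)\mapsto(V^*,\tilde\eta),\qquad(\tilde V,\xi^+)\mapsto(\tilde V,\tilde\eta).
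\end{equation}
The added atom has $x\cdot\om=1-sa>1$ in $\eta$ and $x\cdot\om=1-\tilde s\tilde a>1$ in $\tilde\eta$. So it stays in the half-space $\{x\cdot\om>1\}$ along all three motions, except in $\xi^+$ itself. It also stays in the shell $\{1\leq|x|\leq1+4\tau\ell\}$, while all other atoms stay in $\{|x|>1+6\tau\ell\}$. Thus the motions (\ref{4.3}) are pieces of $\Phi$-trajectories.

Consider the four pairs of a time and a state
\[
Z_1=(t+s,V,\eta),\quad Z_2=(t+s,V^*,\eta),\quad Z_3=(t+\tilde s,V^*,\tilde\eta),\quad Z_4=(t+\tilde s,\tilde V,\tilde\eta).
\]
We claim that each $Z_i$ maps the restriction of $m$ to regular tuples to a measure which does not exceed
\begin{equation}\label{4.4}
\Gamma\cdot n^{-1}\bbI_{[0,n]}(t)\,dt\times P,\qquad\mbox{where }\ \Gamma=C\tau^{-2}e^{CU}.
\end{equation}

We begin with $Z_1$. Fix all variables except $\xi$. The shift of the atoms preserves $h(w)dx\,dw$, and in a regular tuple no atom of $\xi$ lies in the unit ball before or after it. So on regular tuples the law of the shifted atoms of $\xi$ is at most $\Pi$. Next, for fixed $V$ and $v$ the map $(\om,s)\mapsto x=\om+s(v-V)$ is one-to-one on $\{sa<0\}$, and $dx=|a|\,d\om\,ds\geq\tau\,d\om\,ds$. The density of $s$ is at most $2U/\tau$. So the added atom is distributed by a measure not exceeding $2U\tau^{-2}\nu$. Since it is the only atom of $\eta$ in the shell, (\ref{3.1}) yields the claim for $Z_1$. The same argument with $\tilde V,\tilde s$ in place of $V,s$ applies to $Z_4$.

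The pair $Z_1$ does not depend on $\tilde V$. For each of the two values of $q$, the map $\tilde V\mapsto V^*$ is affine with the Jacobian $(1+s/q)^d\geq2^{-d}$, and $H(\tilde V)\leq e^{CU}H(V^*)$. So the claim for $Z_1$ implies the claim for $Z_2$. Finally, $Z_3$ is obtained from $Z_2$ by applying $\Phi_\tau$ or $\Phi_{-\tau}$ and shifting the time. As $\Phi$ preserves $P$, the claim is proved.

Now pass from $\psi$ to $\tilde\psi$ through the values of $\vf$ at $Z_1,Z_2,Z_3,Z_4$. The function $\bar\vf$ takes equal values at $Z_1$ and $Z_2$, and also at $Z_3$ and $Z_4$. To the other three steps we apply (\ref{4.1}) along the motions (\ref{4.3}). Writing $Z_i=(t_i,X_i)$, we obtain
\[
|\psi-\tilde\psi|\leq\sum_{i=1}^4\Big(|\vf_{t_i}-\bar\vf_{t_i}|(X_i)+\int_{-2\tau}^{2\tau}|S\vf_{t_i+u}|(\Phi_uX_i)\,du\Big).
\]
By (\ref{4.4}), the invariance of $P$ and (\ref{4.2}), the integral of $|\psi-\tilde\psi|^2$ over regular tuples is at most $C\Gamma e^{19U^2}n^{-1}\leq C\beta^2$.
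\end{proof}

\subsection{Removing an atom}
\begin{lemma}\label{lem4.2}
$\|\Delta\|_m\leq Ce^{11U^2}n^{-1/6}$.
\end{lemma}
\begin{proof}
Set $\Theta=\psi-\bar\vf_t(\xi)$. By (\ref{4.2}) and Lemma \ref{lem4.1},
\begin{equation}\label{4.5}
\|\Theta-\Delta\|_m\leq C\beta,\qquad\|\Theta-\bar\Theta\|_m\leq C\beta .
\end{equation}
Let $p_t(X)$ be the probability that the process started from $X$ at time $t$ is not well defined or has $|V|>U$ somewhere in $[t,T]$. By Lemma \ref{lem3.4}, $\int p_t\,dP\leq CT^{-9}$.

Suppose that $v\cdot\om>U$ or $|a|\in I$, and run the processes with and without the atom $(\om,v)$ using the same noise. If $a\in I$, this atom is moved to $-\om$ at once. In all cases, by (\ref{3.8}), it does not affect the ball as long as $|V|\leq U$. Hence $|\Delta|\leq2p_t(V,\xi)$, and so
\begin{equation}\label{4.6}
\|\Theta\,\bbI_{v\cdot\om>U}\|_m+\|\Theta\,\bbI_{|a|\in I}\|_m\leq C\beta .
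\end{equation}

Let $J$ act on the coordinates $(V,v)$ of the tuple by (\ref{1.1}). It preserves both $m$ and $|a|$. If $|a|\notin I$, then the tuple and its image are the states just before and just after an elastic collision, in some order, and so $\Theta\circ J=\Theta$ there. Together with (\ref{4.6}) this gives $\|\Theta\circ J-\Theta\|_m\leq C\beta$, and by (\ref{4.5}),
\begin{equation}\label{4.7}
\|\bar\Theta\circ J-\bar\Theta\|_m\leq C\beta .
\end{equation}

Of the arguments of $\bar\Theta$, the map $J$ changes only $y=v\cdot\om$, which it sends to
\[
y'=-(1-\ka)y+(2-\ka)V\cdot\om .
\]
Given the other arguments, $y$ and $y'$ are jointly Gaussian standard variables with the correlation $-(1-\ka)$. If a function $F$ has coefficients $c_k$ in the orthonormal basis of Hermite polynomials, then
\[
E(F(y')-F(y))^2=2\sum_{k\geq1}c_k^2\big(1-(\ka-1)^k\big)\geq2\ka\Var F(y).
\]
Let $\Theta^*$ be the average of $\bar\Theta$ over $y$. By (\ref{4.5}) and (\ref{4.7}) we get $\|\Theta-\Theta^*\|_m\leq C\beta$. Since $\Theta^*$ does not depend on $y$, (\ref{4.6}) yields
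\[
\|\Theta^*\|_m^2\int_U^\infty h_1(y)\,dy=\|\Theta^*\,\bbI_{v\cdot\om>U}\|_m^2\leq C\beta^2 .
\]
The integral is at least $ce^{-U^2}$, and the lemma follows from (\ref{4.5}).
\end{proof}

\subsection{Completing the proof of Theorem \ref{thm2.3}}
Let $1\leq t\leq n/2$ and $u=[n^{1/12}]$. Let $\gamma_t(X)$ be the expectation of $g$ for the process run backwards from $X$ at time $t$, with the same convention as for $\vf_t$. By the Markov property,
\begin{equation}\label{4.8}
|\Cov(g,f)|=|\Cov_P(\gamma_t,\vf_t)|\leq\|\vf_t-\bar\vf_t\|_2+|\Cov_\Pi(\bar\gamma_t,\bar\vf_t)| .
\end{equation}

Given $\xi$, choose $V$ with the density $H$ and run the process from $(V,\xi)$ at time $t$, backwards or forwards. Let $\cA^-$ be the set of atoms $z$ whose free path meets the ball during $[-T,t]$ in the backward run. In the forward run let $s(z)$ be the first time when the free path of $z$ meets the ball, and let $\cA^+=\{z:\ t+u<s(z)\leq T\}$. An added atom changes nothing before its first contact. Using the strong Markov property at the time $s(z)$, we obtain
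\begin{align*}
|D_z\bar\gamma_t(\xi)|&\leq2P\{z\in\cA^-\,|\,\xi\},\\
|D_z\bar\vf_t(\xi)|&\leq E\big(|\Delta|\,\bbI_{s(z)\leq t+u}\,\big|\,\xi\big)+2P\{z\in\cA^+\,|\,\xi\}.
\end{align*}
Here $\Delta$ is evaluated at the time $s(z)$, the place and the velocity of this contact, and the state $X(s(z))$ of the process without $z$. By (\ref{3.7}) both difference functions are integrable with respect to $\Pi\times\nu$. They are also bounded, so (\ref{3.2}) applies.

In the term containing $\Delta$ we use $|D_z\bar\gamma_t|\leq2$, change variables by (\ref{3.7}), bound $\chi$ by $1$, and recall that $X(s)$ has the law $P$. This gives
\begin{equation}\label{4.9}
\begin{split}
|\Cov_\Pi(\bar\gamma_t,\bar\vf_t)|\leq{}&2\int_t^{t+u}\!\!\int|\Delta(s,\om,v,X)|\,a_+\,\rho\,d\om\,h(v)dv\,P(dX)\,ds\\
&+4\sup_\theta E\nu(\cA^-\cap\cA^+).
\end{split}
\end{equation}
In the last term the two runs start from $\xi$ and $\xi^\theta$ and are conditionally independent. We only need that each of them is stationary.

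Let $Q_i^-$ and $Q_j^+$ be the positions of the ball in these runs at the times $t-i$ and $t+j$, relative to its position at time $t$. Let $l_i^-$ and $l_j^+$ be the lengths of its paths during $[t-i-1,t-i]$ and $[t+j,t+j+1]$. By stationarity, the moments of these lengths are bounded by those of $|V|$. If $(x,v)\in\cA^-\cap\cA^+$ and $k-1\leq|v|<k$, then for some integers $i\geq0$ and $j\geq u$,
\[
|x-iv-Q_i^-|\leq R,\qquad|x+jv-Q_j^+|\leq R,\qquad\mbox{where }R=1+k+l_i^-+l_j^+ .
\]
These inequalities confine $v$ to a ball of radius $2R/(i+j)$ and, given $v$, they confine $x$ to a ball of radius $R$. Since $ER^{2d}\leq Ck^{2d}$ and $d\geq3$,
\begin{equation}\label{4.10}
E\nu(\cA^-\cap\cA^+)\leq C\sum_{k\geq1}k^{2d}e^{-(k-1)^2/2}\sum_{i\geq0}\sum_{j\geq u}(i+j)^{-d}\leq Cu^{2-d}\leq Cu^{-1}.
\end{equation}

The left hand side of (\ref{4.8}) does not depend on $t$, so we may average over $t\in[1,n/2]$. The average of the first term on the right of (\ref{4.9}) is at most $Cu\int|\Delta|\,a_+\,dm\leq Cu\|\Delta\|_m$. By (\ref{4.2}), (\ref{4.10}) and Lemma \ref{lem4.2},
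\[
|\Cov(g,f)|\leq C\big(e^{10U^2}n^{-1/2}+u\,e^{11U^2}n^{-1/6}+u^{-1}\big)\leq Cn^{\frac{1320}\mu-\frac1{12}},
\]
because $e^{U^2}=n^{120/\mu}$. As $\frac{1320}\mu<\frac1{12}-\frac2{25}$, this proves (\ref{2.5}).\qed

\section{Strong approximations}\label{sec5}

From now on we deal only with the true system. By rotation invariance, $Q(t)$ has mean zero and the covariance matrix $\Sigma(t)\,\mathrm{Id}$, where $\Sigma(t)=E(Q(t)\cdot e)^2$.

\subsection{The diffusion coefficient}
\begin{lemma}\label{lem5.1}
There is $\sig\geq0$ such that for all $t\geq1$,
\begin{equation}\label{5.1}
|\Sigma(t)-\sig^2t|\leq Ct^{59/60}\qquad\mbox{and}\qquad E\sup_{0\leq s\leq t}|Q(s)|^4\leq Ct^2 .
\end{equation}
\end{lemma}
\begin{proof}
We use Davydov's inequality \cite{Dav}: if the covariances of variables bounded by $1$ and measurable with respect to two given $\sig$-algebras do not exceed $\alpha$, then $|\Cov(G,F)|\leq C\alpha^{1-\frac1p-\frac1q}\|G\|_p\|F\|_q$ for all $G,F$ measurable with respect to them, provided $\frac1p+\frac1q<1$.

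Let $G$ and $F$ be the increments of $Q\cdot e$ over $[-t_1,0]$ and $[0,t_2]$, where $t_1,t_2\leq t$ and $t\geq4$. Let $F'$ be the increment over $[0,t_2]\cap[\sqrt t,\infty)$, and put $\vartheta=300/\mu$. By (\ref{2.4}), the $L^8$ norms of $G,F,F'$ are at most $Ct^{\frac12+\vartheta}$, and $\|F-F'\|_8\leq Ct^{\frac14+\vartheta}$. By (\ref{2.5}) with $n=\sqrt t$, we can apply Davydov's inequality to powers of $G$ and $F'$ with $\alpha=Ct^{-1/25}$. For $i,j\geq1$, $i+j\leq4$, taking $p=8/i$ and $q=8/j$, we get
\begin{equation}\label{5.2}
|\Cov(G^i,F^j)|\leq Ct^{(i+j)(\frac12+\vartheta)}\big(t^{-1/50}+t^{-1/4}\big)\leq Ct^{\frac{i+j}2-\frac1{60}} .
\end{equation}
For $1\leq t\leq4$ this bound is trivial.

In particular, $|\Sigma(t_1+t_2)-\Sigma(t_1)-\Sigma(t_2)|\leq Ct^{59/60}$. So the limit $\Lambda(t)=\lim_k2^{-k}\Sigma(2^kt)$ exists for all $t>0$, and $|\Lambda(t)-\Sigma(t)|\leq Ct^{59/60}$ for $t\geq1$. The function $\Lambda$ is additive and nonnegative, hence $\Lambda(t)=\sig^2t$ for some $\sig\geq0$.

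Let $\Sigma_4(t)=E(Q(t)\cdot e)^4$. Expanding $(G+F)^4$ and using (\ref{5.2}), we see that $\Sigma_4(2t)\leq2\Sigma_4(t)+Ct^2$ for $t\geq1$. Also $\Sigma_4(t)\leq Ct^4$ for all $t$. Therefore $\Sigma_4(t)\leq Ct^2$ for all $t>0$, that is, $E|Q(t)-Q(s)|^4\leq C|t-s|^2$. For a continuous process this implies the second bound in (\ref{5.1}) (see Theorem 10.2 in \cite{Bil}).
\end{proof}

The lower bound for $\sig$ is the Cram\'er--Rao inequality for the family of Galilean shifts of $P$. It is a multidimensional counterpart of the lower bounds in \cite{SS} and \cite{ST1}.

\begin{lemma}\label{lem5.2}
For all $t>0$ we have $\Sigma(t)\geq t^2/(\mu+2\rho|\bbS|t)$. In particular, $\sig^2\geq(2\rho|\bbS|)^{-1}$.
\end{lemma}
\begin{proof}
It suffices to prove the inequality on a torus. Indeed, the laws of $Q(t)$ converge as $L\to\infty$ by the proof of Lemma \ref{lem3.2}, and $\|Q(t)\|_4\leq Ct$ uniformly in $L$.

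Let $F=Q(t)\cdot e$. Adding $\theta e$ to all velocities leaves the relative motion unchanged and adds $\theta t$ to $F$. Differentiating the Gaussian densities at $\theta=0$, we get
\[
t=E\Big(F\Big(\mu V(0)\cdot e+\sum_{(x,v)\in\xi}v\cdot e\Big)\Big),
\]
where $\xi$ is the initial configuration. Let $\cA$ be the set of $z$ whose free path meets the ball during $[0,t]$. Adding an atom outside $\cA$ does not change the motion of the ball, while an atom added inside $\cA$ has a contact by time $t$. Since $\int v\,d\nu=0$, (\ref{3.1}) gives
\[
E\Big(F\sum_{\xi\setminus\cA}v\cdot e\Big)=E\Big(F\int_{\cA^c}v\cdot e\,d\nu\Big)=-E\Big(F\int_\cA v\cdot e\,d\nu\Big).
\]
Thus $t=E\big(F(\mu V(0)\cdot e+M)\big)$, where $M=\sum_{\xi\cap\cA}v\cdot e-\int_\cA v\cdot e\,d\nu$.

By Lemma \ref{lem3.3}, $M$ is a compensated sum over first contacts. So it is orthogonal to $V(0)$, and
\[
EM^2\leq t\rho\int(v\cdot e)^2a_+\,h(v)H(V)\,dv\,dV\,d\om\leq2\rho|\bbS|t .
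\]
In the last step we used the Cauchy--Schwarz inequality and the Gaussian moments $E(v\cdot e)^4=3$ and $Ea_+^2\leq1$. Hence $t^2\leq EF^2\,(\mu+2\rho|\bbS|t)$.
\end{proof}

\subsection{Characteristic functions estimates}
The next lemma plays the role of Lemmas 3.8 and 4.3 of \cite{Ki} and follows their decomposition into blocks and gaps.

\begin{lemma}\label{lem5.3}
For all $t\geq1$ and $w\in\bbR^d$,
\begin{equation}\label{5.3}
E\Big|E\big(e^{iw\cdot Q(t)/\sqrt t}\,\big|\,\cF_{-t^2,0}\big)-e^{-\sig^2|w|^2/2}\Big|\leq C(1+|w|)^4\,t^{-1/100}.
\end{equation}
\end{lemma}
\begin{proof}
We may assume that $t$ is large. Let $k=[t^{1/50}]$ and $n=\sqrt t$. Divide $[0,t]$ into $k$ equal intervals, each consisting of a gap of length $n$ followed by a block of length $l=t/k-n$. Let $y_1,\dots,y_k$ be the increments of $w\cdot Q/\sqrt t$ over the blocks. By (\ref{5.1}),
\[
E\big|w\cdot Q(t)/\sqrt t-(y_1+\dots+y_k)\big|\leq C|w|\,k\,t^{-1/4}.
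\]
If $f$ is $\cF_{n,t}$-measurable and $|f|\leq1$, then (\ref{2.5}) gives $E|E(f|\cF_{-t^2,0})-Ef|\leq Ct^{-1/25}$. We use this at the first gap, and we use (\ref{2.5}) with stationarity at each of the other ga, and we use (\ref{2.5}) with stationarity at each of the other gaps. This yields
\[
E\big|E(e^{i(y_1+\dots+y_k)}|\cF_{-t^2,0})-(Ee^{iy_1})^k\big|\leq Ckt^{-1/25}\leq Ct^{-1/50}.
\]
Next, $Ey_1=0$, and by (\ref{5.1}) we have $E|y_1|^3\leq C|w|^3k^{-3/2}$ and
\[
\big|kEy_1^2-\sig^2|w|^2\big|\leq C|w|^2\big(kn/t+l^{-1/60}\big)\leq C|w|^2t^{-1/100}.
\]
By the Taylor formula,
\begin{align*}
\big|(Ee^{iy_1})^k-e^{-\sig^2|w|^2/2}\big|&\leq k\,\big|Ee^{iy_1}-e^{-\sig^2|w|^2/(2k)}\big|\\
&\leq C\big(|w|^2t^{-1/100}+|w|^3k^{-1/2}+|w|^4k^{-1}\big).
\end{align*}
These estimates together give (\ref{5.3}).
\end{proof}

\subsection{Proof of Theorem \ref{thm2.1}}
Lemmas \ref{lem5.1} and \ref{lem5.2} give (\ref{2.2}) and the lower bound for $\sig$. For (\ref{2.3}) we use the following case of Theorem 1 in \cite{BP}.

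\begin{theorem}\label{thm5.4}
Let $Y_j$, $j\geq1$, be random vectors in $\bbR^d$ adapted to a filtration $\cG_j$, $j\geq0$, and let $\pi$ be a distribution on $\bbR^d$ with the characteristic function $\hat\pi$. Suppose that $K_j\geq10^8d$, that $\pi\{x:|x|>K_j/4\}\leq\delta_j$, and that
\[
E\big|E(e^{iw\cdot Y_j}|\cG_{j-1})-\hat\pi(w)\big|\leq\lambda_j\quad\mbox{whenever }|w|\leq K_j .
\]
Then a copy of the sequence $(Y_j)$ can be constructed together with independent vectors $G_j$ of distribution $\pi$ so that $P\{|Y_j-G_j|\geq\alpha_j\}\leq\alpha_j$ for all $j\geq2$, where
\[
\alpha_j=16d\,K_j^{-1}\log K_j+4\lambda_j^{1/2}K_j^d+\delta_j .
\]
\end{theorem}

Let $b=200(3d+8)$, $t_j=j^b$, $T_0=0$ and $T_j=t_1+\dots+t_j$. Take
\[
Y_j=t_j^{-1/2}\big(Q(T_j)-Q(T_{j-1})\big),\qquad\cG_j=\cF_{0,T_j},\qquad K_j=10^8d\,j^3,
\]
and let $\pi$ be the centered Gaussian law with the covariance matrix $\sig^2\mathrm{Id}$. Since $T_{j-1}\leq t_j^2$, Lemma \ref{lem5.3} and stationarity allow us to take $\lambda_j=Cj^{12-b/100}$. We can also take $\delta_j=Cj^{-6}$. Then $\alpha_j\leq Cj^{-2}$, and by the Borel--Cantelli lemma $|Y_j-G_j|=O(j^{-2})$ a.s.

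On an extension of the probability space, sample the initial state of the mechanical system from its conditional law given $(Y_j)$. Using independent Brownian bridges, construct there a standard Brownian motion $W$ with $\sig(W(T_j)-W(T_{j-1}))=t_j^{1/2}G_j$. Then
\[
|Q(T_j)-\sig W(T_j)|\leq\sum_{i\leq j}t_i^{1/2}|Y_i-G_i|=O(t_j^{1/2})\quad\mbox{a.s.}
\]
By (\ref{5.1}), the oscillation of $Q$ on $[T_{j-1},T_j]$ exceeds $t_j^{1/2}j^{1/3}$ with probability at most $Cj^{-4/3}$, and the same is true for $\sig W$. By the Borel--Cantelli lemma again,
\[
\sup_{0\leq s\leq T_j}|Q(s)-\sig W(s)|=O\big(j^{\frac b2+\frac13}\big)=O\big(T_{j-1}^{\frac12-\frac1{6(b+1)}}\big)\quad\mbox{a.s.}
\]
Since $6(b+1)\leq7000d$ for $d\geq3$, this proves (\ref{2.3}).\qed

\subsection{Proof of Corollary \ref{cor2.2}}
Let $W^\ve(t)=\sqrt\ve\,W(t/\ve)$. By (\ref{2.3}), $\sup_{0\leq t\leq1}|Q^\ve(t)-\sig W^\ve(t)|=O(\ve^\delta)$ a.s. Each $W^\ve$ is a standard Brownian motion, which gives the weak convergence. By Strassen's theorem \cite{Str}, the set described in the corollary is a.s. the set of limit points of $(2\log\log\frac1\ve)^{-1/2}W^\ve$. Hence it is also the set of limit points of $(2\sig^2\log\log\frac1\ve)^{-1/2}Q^\ve$. This property depends only on the law of $Q$, so it holds on the original probability space.\qed

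\end{document}
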